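\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\id}{id}
\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\jj}{\mathfrak{j}}
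\newcommand{\OO}{\mathcal{O}}
\newcommand{\Hgr}{\mathcal{H}^{\mathrm{gr}}}

\begin{document}

\title{A global Murphy's Law for the Hilbert scheme of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every quasi-projective scheme $X$ over $\ZZ$ we find an open subscheme of a
Hilbert scheme of points on affine space which is a vector bundle over the
product of $X$ and a homogeneous space. It parameterizes local algebras, and $X$
classifies their associated graded algebras exactly. In particular Vakil's
Murphy's Law holds with no retraction, and every variety over a number field or
a finite field is stably birational to an elementary component. The algebras are
built from an incidence configuration and a random tripartite graph.
\end{abstract}
\maketitle

\section{Introduction}

A moduli space satisfies \emph{Murphy's Law} if every singularity of finite type
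over $\ZZ$ occurs on it up to smooth morphisms \cite{Vakil}. For Hilbert schemes
of points, Erman proved this for the strata with fixed Hilbert function
\cite{Erman}. Jelisiejew proved it up to retraction for
$\Hilb(\AAA^{16}_{\ZZ})$, and deduced that this scheme is non-reduced and has
components in characteristic $p$ \cite{Pathologies}. A retraction bounds the
complexity of a local ring from below, but its fibres are not controlled. This
leaves the following question.

\begin{question}[{\cite[Question~1.1]{Erman}}]\label{q:local}
Does every singularity type of finite type over $\ZZ$ occur on some
$\Hilb_d(\AAA^n_{\ZZ})$?
\end{question}

Murphy's Law is a local statement and ignores smooth factors, so it cannot tell
an elliptic curve from a line. That the global geometry is also complicated was
shown by Farkas, Pandharipande and Sammartano, who used the method of
\cite{Pathologies} to find components dominating moduli spaces of curves
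\cite{FPS}. The global form of Question~\ref{q:local} is the following.

\begin{question}\label{q:global}
Which schemes are moduli spaces for open families of finite algebras? Which
stable birational types occur among components of Hilbert schemes of points?
\end{question}

We show that there is no restriction.

\begin{theorem}\label{thm:main}
Let $X$ be a nonempty quasi-projective scheme over $\ZZ$. There are integers
$n,d$, an open subscheme $\mathcal U\subset\Hilb_d(\AAA^n_{\ZZ})$ and a split
connected reductive subgroup $H\subset\GL_{n,\ZZ}$ with the following properties.
\begin{enumerate}
\item The scheme $\mathcal U$ is the total space of a vector bundle over
$X\times(\GL_n/H)$. The second factor is smooth over $\ZZ$ and stably rational
over every field.
\item Let $\kk$ be an algebraically closed field. Every point of
$\mathcal U(\kk)$ is a local algebra of embedding dimension $n$ and socle degree
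three, and $\mathcal U(\kk)$ is a union of isomorphism classes.
\item Two points of $\mathcal U(\kk)$ have the same image in $X(\kk)$ if and only
if their associated graded algebras are isomorphic.
\end{enumerate}
\end{theorem}

The scheme $X$ may be projective, reducible, non-reduced or not flat over $\ZZ$.
By (3), no auxiliary moduli are added to $X$ at the level of graded algebras. By
(1), Question~\ref{q:local} has a positive answer, and the components of
$\mathcal U$ correspond to those of $X$, with the same multiplicities and the
same stable birational types; see Section~\ref{sec:cor}. Socle degree three is
the first possible one, since the algebras of socle degree two with a given
Hilbert function form a Grassmannian.

\smallskip
We now describe the proof. Following \cite{Elementary,Pathologies}, we say that a
homogeneous ideal $I\subset S=\kk[x_1,\dots,x_n]$ of finite colength has
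\emph{trivial negative tangents} (TNT) if the partial derivatives form a basis of
$\Hom_S(I,S/I)_{<0}$. Near such an ideal the Hilbert scheme is, up to
translations, its Bia\l ynicki-Birula cell. The cell retracts to the scheme
$\Hgr$ of homogeneous ideals, and this retraction is the source of the
uncontrolled fibres. If $I$ is generated by quadrics and $S/I$ vanishes in degree
four, the retraction is a vector bundle. We therefore look for quadratic algebras
of this kind which have TNT and whose graded deformations are exactly $X$. The
proof then follows the diagram
\[
\Hilb_d(\AAA^n_{\ZZ})\ \xleftarrow{\ \text{open}\ }\ \AAA^n\times E\
\xrightarrow{\ \text{vector bundle}\ }\ X\times(\GL_n/H)\
\xrightarrow{\ \text{open}\ }\ \Hgr .
\]

First we write $X$ as a scheme of configurations of linear subspaces. This is in
the tradition of von Staudt and Mn\"ev; see \cite{LeeVakil} for the
scheme-theoretic version, and \cite{Reineke} for a similar use of the Veronese
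embedding. A configuration gives a quadratic algebra whose variables come in
blocks, indexed by the vertices of a tripartite graph. Three colours force degree
four to vanish. This algebra has many unwanted deformations, and we remove them
by two devices, which play the role of the frames of \cite{Pathologies}.
\begin{itemize}
\item We enlarge the graph by many \emph{auxiliary} vertices, joined at random.
Their zero products obstruct the deformations that mix different blocks.
\item We tensor each block with three out of twenty fixed planes, which multiply
as in a polynomial ring. The resulting $2\times2$ minors obstruct the
deformations of the relations inside one block.
\end{itemize}
The tangent computation proceeds one multidegree at a time, as it does for
Stanley--Reisner rings \cite{AC}. It uses only syzygies that involve an auxiliary
vertex. These lift along every deformation of the subspaces, which is why the
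argument works over an arbitrarily singular $X$ and in all characteristics.

The theorem has two limitations. The dimension $n$ depends on $X$ and is very
large, whereas \cite{Pathologies} works with $n=16$; in particular we say nothing
about $\Hilb(\AAA^3)$. Also, the vector bundle in (1) contains non-graded algebras
with moduli, and we cannot remove them. Doing so for $X=\Spec\ZZ$ would produce a
rigid fat point.

In Section~\ref{sec:inc} we realize $X$ by an incidence scheme. In
Section~\ref{sec:tan} we construct the algebras and compute their tangent spaces.
Section~\ref{sec:BB} contains the two open immersions and the proof of
Theorem~\ref{thm:main}. Section~\ref{sec:cor} gives consequences and examples.

\section{Incidence schemes}\label{sec:inc}

Fix an integer $N$, a finite set $\Omega$, ranks $w_i$ for $i\in\Omega$, and a
list of ordered pairs of distinct elements of $\Omega$. The \emph{incidence
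scheme} $\Inc$ parameterizes subbundles $W_i\subset\OO^N$ of rank $w_i$ such that
$W_i\subset W_j$ for every listed pair $(i,j)$. It is closed in a product of
Grassmannians over $\ZZ$, and $\PGL_N$ acts on it.

\begin{proposition}\label{prop:inc}
For every quasi-projective $\ZZ$-scheme $X$ there is an incidence scheme with a
$\PGL_N$-stable open subscheme equivariantly isomorphic to $\PGL_N\times X$.
\end{proposition}

\begin{proof}
Write $X$ as an open subscheme of a closed subscheme $\overline X$ of the
projective space of lines in a free module $P_1$, cut out by forms of one degree
$D\ge1$. Put $P_s=P_1^{\otimes s}$ and
$\ZZ^N=P_1\oplus\dots\oplus P_D\oplus\ZZ^2$, with the monomial basis
$e_1,\dots,e_N$.

Begin with $N+1$ lines in general position. This is an open condition, and such
tuples form a $\PGL_N$-torsor. So we may assume that the lines are
$\langle e_1\rangle,\dots,\langle e_N\rangle,\langle\sum e_i\rangle$, and it
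remains to realize $\overline X$ with these lines fixed.

Suppose that $W,W'$ belong to the configuration and that $\OO^N/(W+W')$ is always
locally free of one constant rank. Then $W+W'$ and $W\cap W'$ are subbundles, and
each is the unique subbundle of its rank satisfying the two evident inclusions.
Adding either one to the configuration does not change the scheme. We call the
subbundles obtained by such steps \emph{constructible}.

Coordinate subspaces are constructible. For distinct $i,j,k$ and $c\in\ZZ$ we
have
\begin{align*}
\langle e_i+e_j\rangle&=\langle e_i,e_j\rangle\cap
 \langle \textstyle\sum e_s,\ e_t\ (t\ne i,j)\rangle,\\
\langle e_i-e_j\rangle&=\langle e_i,e_j\rangle\cap\langle e_i+e_k,\ e_j+e_k\rangle,\\
\langle e_i+ce_j+e_k\rangle&=\langle e_i+ce_j,\ e_k\rangle\cap\langle e_i+e_k,\ e_j\rangle,\\
\langle e_i+(c\pm1)e_j\rangle&=\langle e_i,e_j\rangle\cap\langle e_i+ce_j+e_k,\ e_k\mp e_j\rangle .
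\end{align*}
All these steps are allowed over $\ZZ$. Hence every line $\langle e_i+ce_j\rangle$
is constructible. So is the graph $\Gamma_\varphi$ of a map
$\varphi\colon P'\to P''$ between disjoint coordinate subspaces, provided that
$\varphi$ sends each basis vector to a multiple of a basis vector. If moreover
$\varphi$ is an isomorphism and $W\subset P'$ is constructible, then so is
\[
\varphi(W)=\big(((W+P'')\cap\Gamma_\varphi)+P'\big)\cap P''.
\]

Now add a line $\ell$ to the configuration and require $\ell\subset P_1$. Suppose
that $\ell^{\otimes s}\subset P_s$ is constructible and $s<D$. The subbundles
$\ell\otimes P_s$ and $P_1\otimes\ell^{\otimes s}$ of $P_{s+1}$ are direct sums of
coordinate copies of $\ell$ and of $\ell^{\otimes s}$, so they are constructible.
Their sum has constant rank and their intersection is $\ell^{\otimes(s+1)}$. Thus
$\ell^{\otimes D}$ is constructible. Each equation of $\overline X$ is given by a
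linear map $\varphi\colon P_D\to\ZZ e_N$, and it vanishes on $\ell$ exactly when
$\ell^{\otimes D}\subset\Gamma_\varphi$. Requiring these inclusions gives
$\overline X$.
\end{proof}

We fix such an incidence scheme for the rest of the paper, and we identify $X$
with $\{1\}\times X\subset\Inc$.

\section{Tangent spaces}\label{sec:tan}

\subsection{The graph}
Our graphs have vertices of three colours, and adjacent vertices have different
colours. A \emph{face} is a set of pairwise adjacent vertices. It may be empty,
and it has at most three elements.

The \emph{principal} vertices are a vertex $0$ of colour $1$ and, for each
$i\in\Omega$, vertices $i'$ and $i''$ of colours $2$ and $3$. We join $0$ to all
other principal vertices, $i'$ to $i''$ for every $i$, and $i'$ to $j''$ for every
listed pair $(i,j)$.

A \emph{label} is a three-element subset of $\{1,\dots,20\}$. Every vertex $a$ will
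carry a label $J(a)$. The principal vertices of colours $1,2,3$ get the labels
$\{1,2,3\}$, $\{4,5,6\}$, $\{7,8,9\}$ respectively.

\begin{lemma}\label{lem:graph}
For arbitrarily large $t$ one can add $t$ coloured and labelled \emph{auxiliary}
vertices, and edges meeting them, so that the following hold.
\begin{enumerate}
\item[(G1)] Adjacent vertices have different labels.
\item[(G2)] Let $\Sigma$ be a set of at most seven vertices. Fix a colour, a label,
and a subset $\Sigma'\subset\Sigma$ containing no vertex of this colour and no
vertex with this label. Then some auxiliary vertex $e\notin\Sigma$ has this colour
and this label, and its set of neighbours in $\Sigma$ is exactly $\Sigma'$.
\item[(G3)] Every vertex has at least $0.65\,t$ auxiliary non-neighbours. Any two
distinct vertices have at most $0.52\,t$ common auxiliary non-neighbours.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $M$ auxiliary vertices for each choice of colour and label. Consider the
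pairs of vertices with different colours and different labels, not both principal,
and join each such pair independently with probability $1/2$. Then (G1) holds. One
instance of (G2) fails with probability at most $(1-2^{-7})^{M-7}$.

The expected number of auxiliary non-neighbours of a vertex is at least $2t/3$.
For two distinct vertices, the expected number of common ones is at most
\[
\Big(\tfrac13+\tfrac23\cdot\tfrac14+2\tbinom{20}{3}^{-1}\Big)t+2<0.502\,t+2 .
\]
By Chernoff's inequality, one instance of (G3) fails with probability
exponentially small in $M$. The number of instances of (G2) and (G3) is polynomial
in $M$, so all of them hold with positive probability when $M$ is large.
\end{proof}

Fix such a graph with $t$ large, and put $L=400\,t$. Choose pairwise distinct odd
integers $m_e\in[L,1.01L]$, one for each auxiliary vertex $e$. We may assume
$L>N$.

\subsection{The algebra}
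Put $R_0=\ZZ^N$, put $R_a=\ZZ$ for the other principal vertices, and put
$R_e=\ZZ^{m_e}$ for auxiliary $e$. Let $U_1,\dots,U_{20}$ be free modules of rank
two. We use the same letters after any base change.

A \emph{datum} $K$ over a ring consists of subbundles $K_{i'},K_{i''}\subset R_0$ of
rank $w_i$, for $i\in\Omega$. No inclusions are required. For a face $\sigma$ let
$R_\sigma=\bigotimes_{a\in\sigma}R_a$, where the factor $R_0$, if present, is
replaced by its quotient by the sum of the $K_a$ with $a\in\sigma\setminus\{0\}$
principal. Put
\[
A_\sigma=R_\sigma\otimes\bigotimes_{j=1}^{20}\Sym^{n_j(\sigma)}U_j,\qquad
n_j(\sigma)=\#\{a\in\sigma: j\in J(a)\},\qquad A=A(K)=\bigoplus_\sigma A_\sigma .
\]
The product $A_\sigma\otimes A_\tau\to A_{\sigma\cup\tau}$ is the natural one if
$\sigma,\tau$ are disjoint and their union is a face, and it is zero otherwise.

Write $V_a=A_{\{a\}}$, $V=\bigoplus V_a$ and $S=\Sym V$. Let $n$ be the rank of $V$,
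and write $A=S/I$ with $I=I(K)$. Both $S$ and $A$ have a \emph{fine} grading by the
free abelian group on the vertices. We identify a face with the sum of its
vertices, and we write $I_{ab}$ for the part of $I$ of fine degree $a+b$.

If $j\in J(a)$ and $j$ is understood, we write $V_a=V_a^\flat\otimes U_j$ and
$x_u=x\otimes u$. For an edge $\{a,b\}$, the module $I_{ab}$ is spanned by the
\emph{swaps} $x_uy_{u'}-x_{u'}y_u$, for $j\in J(a)\cap J(b)$, and by the relations
coming from $K$. For a non-edge, and for $a=b$, it consists of all quadrics of
fine degree $a+b$. We record three facts.

\begin{enumerate}
\item[(A1)] The ideal $I$ is generated by $I_2$, and $A_4=0$. Indeed, the
transpositions generate the symmetric group, so quadrics present $A_\sigma$ for
every triangle $\sigma$. Every monomial whose fine degree is not a face is a
multiple of a monomial in $I_2$.
\item[(A2)] The module $A_\sigma$ is locally free unless $\sigma$ is a principal
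triangle $\{0,i',j''\}$. For such a triangle, it is locally free with $R_\sigma$
of rank $N-w_j$ if and only if $K_{i'}\subset K_{j''}$. So the data satisfying
this for all principal triangles are exactly the points of $\Inc$.
\item[(A3)] Work over a field. Let $e\notin\sigma$ be auxiliary and adjacent to
all vertices of the face $\sigma$. Then the product of nonzero elements of
$A_\sigma$ and $V_e$ is nonzero, because it is computed in
$R_\sigma\otimes\Sym(R_e\oplus\bigoplus U_j)$. If $J(e)$ is disjoint from the
labels in $\sigma$, then $A_{\sigma+e}=A_\sigma\otimes V_e$.
\end{enumerate}

For the rest of this section $K$ is a point of $\Inc$ over a field $\kk$.

\begin{definition}
A linear map $\delta\colon I_2\to A$ is \emph{admissible} if
$\sum v_s\delta(q_s)=0$ for every linear syzygy $\sum v_sq_s=0$ whose fine degree
involves an auxiliary vertex. Here $v_s\in V$ and $q_s\in I_2$.
\end{definition}

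Restrictions of elements of $\Hom_S(I,A)$ are admissible, and so are the fine
components of an admissible map. In particular a linear map $V\to A$ gives an
admissible map, by extension to a derivation $S\to A$. A tangent vector
$\kappa=(\kappa_a\colon K_a\to R_0/K_a)$ to the space of data gives a map
$\delta_\kappa$, which is $\kappa_a\otimes\id$ on $I_{0a}$ and zero on the other
$I_{ab}$. Our aim is the following statement.

\begin{proposition}\label{prop:tan}
Let $\delta\colon I_2\to A$ be admissible.
\begin{enumerate}
\item If $\delta$ has degree $-2$, then $\delta=0$. If it has degree $-1$, then it
is the derivation given by a unique linear map $V\to\kk$. In particular $I$ has
TNT.
\item If $\delta$ has degree $0$, then it is the sum of the derivation given by an
element of $\End V$ and a map $\delta_\kappa$.
\end{enumerate}
\end{proposition}

We use two kinds of syzygies. Let $e$ be auxiliary and different from $a$ and $b$;
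we allow $a=b$. If $e$ is not adjacent to $a$, then for
$q=\sum x_sy_s\in I_{ab}$, with $x_s\in V_a$, $y_s\in V_b$, and for $z\in V_e$,
\begin{equation}\label{eq:S1}
\delta(q)\,z=\sum_s\delta(x_sz)\,y_s .
\end{equation}
If $j\in J(a)\cap J(e)$ and $q_u=\sum_s (x_s)_u\,y_s$ lies in $I_{ab}$ for all
$u\in U_j$, then
\begin{equation}\label{eq:S2}
\delta(q_u)\,z_{u'}-\delta(q_{u'})\,z_u
=\sum_s\delta\big((x_s)_uz_{u'}-(x_s)_{u'}z_u\big)\,y_s .
\end{equation}
We also use the following consequence of unique factorization.
\begin{equation}\label{eq:div}
\begin{gathered}
\text{If }\alpha\colon U_j\to M\otimes\Sym U_j\text{ is linear and }
u'\alpha(u)=u\,\alpha(u')\text{ for all }u,u',\\
\text{then }\alpha(u)=u\lambda\text{ for some }\lambda\text{ independent of }u.
\end{gathered}
\end{equation}
Here $M$ is any vector space.

A nonzero fine component of degree at most zero maps some $I_{ab}$ to some
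$A_\tau$ with $|\tau|\le2$. After cancellation, its fine degree has one of three
forms: $\tau-a-b$ with $a,b\notin\tau$; or $\tau-b$ with $b\notin\tau$ and
$|\tau|\le1$; or $0$. We treat them in turn.

\subsection{Nonzero fine degrees}

\begin{lemma}\label{lem:two}
An admissible map of fine degree $\tau-a-b$, where $\tau$ is a face with
$|\tau|\le2$ and $a,b\notin\tau$, is zero.
\end{lemma}

\begin{proof}
Such a map vanishes on all quadrics of fine degree other than $a+b$. By (G2) there
is an auxiliary $e\notin\tau\cup\{a,b\}$ adjacent to all of $\tau$ and not adjacent
to $a$. The right side of \eqref{eq:S1} vanishes, so $\delta(q)z=0$. By (A3),
$\delta(q)=0$.
\end{proof}

\begin{lemma}\label{lem:one}
Let $\tau$ be a face with $|\tau|\le1$ and let $b\notin\tau$. An admissible map of
fine degree $\tau-b$ is the derivation given by a unique linear map
$\theta\colon V_b\to A_\tau$.
\end{lemma}

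\begin{proof}
Write $\delta_f\colon I_{bf}\to A_{\tau+f}$ for the components of $\delta$. Call an
auxiliary vertex outside $\tau\cup\{b\}$ \emph{good} if it is adjacent to all of
$\tau$ and not adjacent to $b$. By (G2) there are adjacent good vertices $e,e'$
such that the vertices of $\tau\cup\{e,e'\}$ have pairwise disjoint labels. For
$x\in V_b$, $z\in V_e$ and $z'\in V_{e'}$, equation \eqref{eq:S1} gives
\[
\delta_e(xz)\,z'=\delta_{e'}(xz')\,z\qquad\text{in }A_\tau\otimes V_e\otimes V_{e'} .
\]
Hence $\delta_e(xz)=\theta(x)z$ for a unique $\theta\colon V_b\to A_\tau$. This
proves uniqueness. After subtracting the derivation given by $\theta$, we have
$\delta_e=0$, and we must show that $\delta=0$.

Let $f\ne b$ be a vertex such that $\tau+f$ is a face. If $f$ is adjacent to a good
vertex $g$ with $\delta_g=0$, then $\delta_f=0$ by \eqref{eq:S1} and (A3). By (G2)
there is a path from $e$ to $f$ of length at most three whose inner vertices are
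good. Hence $\delta_f=0$ for all $f\ne b$.

It remains to consider $\delta_b\colon\Sym^2V_b\to A_{\tau+b}$, where we may assume
that $\tau+b$ is a face. By (G1) there is a $j\in J(b)$ which is not in the label
of the vertex of $\tau$, if there is one. Then $A_{\tau+b}=M\otimes U_j$ for a
vector space $M$. Choose an auxiliary vertex $g$ adjacent to all of $\tau+b$, with
$j\in J(g)$. Apply \eqref{eq:S2} to $q_u=x_uy$, where $y\in V_b$, and $z\in V_g^\flat$.
The right side vanishes since $\delta_g=0$. Cancelling $z$ by (A3) and using
\eqref{eq:div}, we get $\delta_b(x_uy)\in M\otimes u$. By symmetry,
$\delta_b(x_ux'_{u'})$ lies in both $M\otimes u$ and $M\otimes u'$. It is therefore
zero when $u,u'$ are independent. Such products span $\Sym^2V_b$.
\end{proof}

Lemmas~\ref{lem:two} and~\ref{lem:one} prove Proposition~\ref{prop:tan}(1), and
they reduce part (2) to fine degree zero.

\subsection{Fine degree zero}
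We remove the planes one at a time. Let $A^{(j)}$ be the algebra defined like $A$
but using only $U_1,\dots,U_j$. Facts (A1)--(A3), the notion of admissibility and
formula \eqref{eq:S2} apply to it as well.

Fix $j\ge1$ and put $U=U_j$ and $C=A^{(j-1)}$. Let $\mathcal J$ be the set of
vertices whose label contains $j$. Thus $A^{(j)}_a=C_a\otimes U$ for
$a\in\mathcal J$.

\begin{lemma}\label{lem:cocycle}
Suppose that bilinear maps $\eta\colon C_a\times C_b\to C_{a+b}$ are given for all
ordered edges $(a,b)$ in $\mathcal J$. Assume that $\eta(x,y)=-\eta(y,x)$, and that
\begin{equation}\label{eq:cocycle}
\eta(x,y)\,z+\eta(y,z)\,x+\eta(z,x)\,y=0
\end{equation}
on every triangle in $\mathcal J$ containing an auxiliary vertex. Then there are
$\theta_a\in\End C_a$, for $a\in\mathcal J$, such that
$\eta(x,y)=\theta_a(x)\,y-x\,\theta_b(y)$ on every edge.
\end{lemma}

\begin{proof}
Say that an auxiliary vertex $e\in\mathcal J$ is \emph{free over} $a\in\mathcal J$
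if it is adjacent to $a$ and $J(e)\cap J(a)=\{j\}$. Seven labels containing $j$
involve at most $15$ indices. So by (G2), any set of at most seven vertices of
$\mathcal J$ that misses some colour has a vertex of that colour which is free over
all of them.

For each auxiliary $e\in\mathcal J$ fix $z_e\in C_e$ and a functional $\zeta_e$
with $\zeta_e(z_e)=1$. If $e$ is free over $a$, then $C_{a+e}=C_a\otimes C_e$, and
we define
\[
\theta_a^e(x)=(\id\otimes\zeta_e)\,\eta(x,z_e).
\]
If $e$ is free over both ends of an edge $\{a,b\}$, then applying $\zeta_e$ to
\eqref{eq:cocycle} gives
\begin{equation}\label{eq:local}
\eta(x,y)=\theta_a^e(x)\,y-x\,\theta_b^e(y).
\end{equation}

Let $\Delta$ be the graph on the auxiliary vertices of $\mathcal J$ in which two
vertices are joined if they are free over each other. For an edge of $\Delta$ put
$s(f,e)=(\zeta_f\otimes\zeta_e)\,\eta(z_f,z_e)$, so that $s(f,e)=-s(e,f)$. Suppose
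that $e,f$ are joined in $\Delta$ and both are free over $a$. Taking $b=f$ and
$y=z_f$ in \eqref{eq:local} and applying $\zeta_f$, we get
\begin{equation}\label{eq:change}
\theta_a^e-\theta_a^f=s(f,e)\cdot\id .
\end{equation}
For every $a\in\mathcal J$, the vertices free over $a$ span a connected subgraph of
$\Delta$, by the first paragraph.

We claim that $s(f,e)=c(e)-c(f)$ for some function $c$ on the vertices of $\Delta$.
The part of $\Delta$ with colours $1$ and $2$ is connected of diameter at most
three. Its cycle space is therefore spanned by closed walks of length at most
seven. Such a walk has a vertex $a$ of colour $3$ which is free over all its
vertices, so $s$ sums to zero along it by \eqref{eq:change}. This defines $c$ on
colours $1$ and $2$.

Now let $a\in\Delta$ have colour $3$. Evaluating \eqref{eq:change} on $z_a$ and
applying $\zeta_a$ gives $s(a,e)-s(a,f)=c(e)-c(f)$. Hence $c(e)-s(a,e)$ is constant
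on the connected graph of neighbours of $a$ in $\Delta$. We define $c(a)$ to be
this constant, and the claim follows.

By \eqref{eq:change} and connectedness, $\theta_a=\theta_a^e-c(e)\id$ does not
depend on $e$. Every edge of $\mathcal J$ has a vertex free over both its ends, so
\eqref{eq:local} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:peel}
Let $\delta$ be an admissible map of fine degree zero for $A^{(j)}$. After
subtracting a derivation that preserves all blocks, $\delta$ vanishes on the swaps
for $U$ and has the form $\delta^\flat\otimes\id$, where $\delta^\flat$ is an
admissible map of fine degree zero for $C$.
\end{lemma}

\begin{proof}
Choose a basis $u_0,u_1$ of $U$ and put $[xy]=x_{u_0}y_{u_1}-x_{u_1}y_{u_0}$. For
an edge $\{a,b\}$ in $\mathcal J$ let
\[
\eta(x,y)=\delta([xy])\in C_{a+b}\otimes\Sym^2U .
\]
On a triangle we have the syzygy $[xy]z_u+[yz]x_u+[zx]y_u=0$. Applying $\delta$ and
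cancelling $u$, we see that the three coordinates of $\eta$ with respect to a basis
of $\Sym^2U$ satisfy \eqref{eq:cocycle}. By Lemma~\ref{lem:cocycle}, each of them
has the form $\theta_a(x)y-x\theta_b(y)$.

For $\varphi\in\End U$, the derivation given by the maps $\theta_a\otimes\varphi$
sends $[xy]$ to
\[
\big(\theta_a(x)y-x\theta_b(y)\big)\otimes
\big(\varphi(u_0)u_1-\varphi(u_1)u_0\big).
\]
The last factor takes all values in $\Sym^2U$, in every characteristic. So after
subtracting three such derivations, $\delta$ vanishes on all swaps for $U$.

Let $\{a,b\}$ be an edge and let $q$ be a quadratic relation of $C$ of fine degree
$a+b$. If neither vertex lies in $\mathcal J$, put $\delta^\flat(q)=\delta(q)$.
Otherwise say $a\in\mathcal J$, and choose an auxiliary $e\in\mathcal J$ adjacent
to $a$ and $b$. The right side of \eqref{eq:S2} now vanishes, so (A3) and
\eqref{eq:div} apply.
\begin{itemize}
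\item If $b\notin\mathcal J$, we get $\delta(q\otimes u)=u\,\delta^\flat(q)$ for
some $\delta^\flat(q)$.
\item If $b\in\mathcal J$, we get $\delta(q\otimes u\otimes u')=u\,\lambda(u')$.
The left side is symmetric in $u,u'$, because $\delta$ kills swaps. A second use
of \eqref{eq:div} gives $\delta(q\otimes u\otimes u')=uu'\,\delta^\flat(q)$.
\end{itemize}
Finally, tensoring a syzygy of $C$ with copies of $u_0$ gives a syzygy of
$A^{(j)}$. Hence $\delta^\flat$ is admissible.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tan}]
It remains to treat fine degree zero. Apply Lemma~\ref{lem:peel} for
$j=20,\dots,1$. The derivations subtracted along the way extend to $A$ by tensoring
with the identity. We arrive at a map of fine degree zero for $A^{(0)}$. The only
edges that carry relations in $A^{(0)}$ are the principal edges $\{0,a\}$, and
there the relations are $K_a$. So this map is a collection
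$\kappa_a\colon K_a\to R_0/K_a$.
\end{proof}

\section{Bia\l ynicki-Birula cells and open immersions}\label{sec:BB}

By (A2), for $x\in X$ the algebras $A(x)$ form a flat family. Let $d$ be their
length. Let $\Hgr$ be the scheme of homogeneous ideals of $S$ with the same Hilbert
function. It is closed in a product of two Grassmannians, those of $I_2$ and $I_3$.

The group
\[
\widetilde H=\prod_{a\text{ principal}}\Gm\times
\prod_{e\text{ auxiliary}}\GL(R_e)\times\prod_{j=1}^{20}\GL(U_j)
\]
acts on $V$, with the first factors scaling the $R_a$. It preserves every ideal
$I(K)$. The kernel of the action is the central torus $\Gm^{20}$, whose element
$(t_j)$ acts by $t_j$ on $U_j$ and by $\prod_{j\in J(a)}t_j^{-1}$ on $R_a$. The
quotient $H$ of $\widetilde H$ by this torus is split reductive, and
$H\to\GL(V)$ is a monomorphism. It is a closed immersion by
\cite[Theorem~5.3.5]{Conrad}, and $\GL(V)/H$ is a smooth scheme over $\ZZ$ by
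\cite[Th\'eor\`eme~4.C]{Anantharaman}. We obtain a morphism
\[
f\colon X\times\GL(V)/H\longrightarrow\Hgr,\qquad (x,g)\longmapsto g\cdot I(x).
\]

Below, $\kk$ is an algebraically closed field. A \emph{small extension} is a
surjection $B\to B_0$ of Artin local rings with residue field $\kk$ whose kernel
$\jj$ is killed by the maximal ideal. Smoothness can be tested on these.

\begin{lemma}\label{lem:inj}
Let $B$ be $\kk$ or $\kk[\varepsilon]/(\varepsilon^2)$. If $x,x'\in X(B)$ and
$g\in\GL(V)(B)$ satisfy $g\cdot I(x)=I(x')$, then $x=x'$ and $g\in H(B)$.
\end{lemma}

\begin{proof}
\emph{Step 1: $g$ preserves every block.} Let $B=\kk$. For $v\in V$ let
$v^\perp=\{y\in V: vy=0\text{ in }A\}$. If $v$ lies in one block, then
$\dim v^\perp\ge0.65\,t\cdot8L$ by (G3).

Suppose instead that $v$ has nonzero components $v_a,v_b$ with $a\neq b$, and let
$y\in v^\perp$. For an auxiliary neighbour $e$ of $a$ we have $v_ay_e+y_av_e=0$, so
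$y_a$ determines $y_e$ by (A3). The same holds for $b$. Hence $y$ is determined by
its components at $a$, at $b$, at the principal vertices, and at the common
auxiliary non-neighbours of $a$ and $b$. By (G3),
\[
\dim v^\perp\le(0.52\,t+2)\cdot8.08\,L+8(N+2|\Omega|)<0.6\,t\cdot8L,
\]
as $t$ is large. So the union of the blocks is intrinsic, and $g$ permutes them.

The auxiliary blocks have distinct dimensions $8m_e>8N$, so $g$ fixes each of them.
By (G2) and (A3), a principal block is determined by the set of auxiliary blocks
that it annihilates. So $g$ fixes these as well.

Let $B=\kk[\varepsilon]/(\varepsilon^2)$. By the field case of the lemma, which we
complete below, we may assume $g=1+\varepsilon\xi$. For $b\ne c$ choose an
auxiliary $e\ne b,c$ adjacent to $c$ and not to $b$. Both ideals contain $V_bV_e$
and are finely graded. So the component $V_b\to V_c$ of $\xi$ has image annihilated
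by $V_e$, and it vanishes by (A3).

\emph{Step 2: $g$ respects the tensor factors.} Write $g=(g_a)$. Let $e$ be an
auxiliary neighbour of $a$ with $J(a)\cap J(e)=\{j\}$. In both ideals,
\[
I_{ae}=V_a^\flat\otimes V_e^\flat\otimes\langle u_0\otimes u_1-u_1\otimes u_0\rangle .
\]
An endomorphism $\xi$ of $V_a$ satisfies $(\xi\otimes\id)I_{ae}\subset I_{ae}$ if
and only if $\xi\in\End(V_a^\flat)\otimes\id$. Hence $g_a$ normalizes this algebra
and its commutant $\End U_j$. By the Skolem--Noether theorem over the local ring
$B$, we have $g_a=g_a^\flat\otimes h$ with $h\in\GL(U_j)$. Likewise
$g_e=g_e^\flat\otimes h'$. Since $h\otimes h'$ preserves the line spanned by
$u_0\otimes u_1-u_1\otimes u_0$, the maps $h$ and $h'$ are proportional.

By (G2), edges of this kind connect all vertices whose label contains $j$. So we
may take the same $h=h_j$ for all of them. Then
$g_a=r_a\otimes\bigotimes_{j\in J(a)}h_j$ with $r_a\in\GL(R_a)$.

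\emph{Step 3.} The element $r_0\in\GL_N(B)$ carries the configuration $x$ to $x'$.
By Proposition~\ref{prop:inc}, $r_0$ is scalar and $x=x'$. Hence $g$ comes from
$\widetilde H(B)$.
\end{proof}

\begin{proposition}\label{prop:graded}
The morphism $f$ is an open immersion.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:inj}, $f$ is injective on geometric points and on tangent
vectors. It is enough to show that it is smooth.

Let $B\to B_0$ be a small extension, and let $I_B\in\Hgr(B)$ reduce to $f(x_0,g_0)$.
As $H$ and $\GL(V)$ are smooth, we may assume $g_0=1$. Let $I$ and $A$ denote the
special fibres. Lift the subbundles of the configuration $x_0$ arbitrarily to a
datum $K$ over $B$; the inclusions may fail. The subbundles $(I_B)_2$ and $I(K)_2$
agree over $B_0$, so they differ by an element
$\delta\in\Hom(I_2,A_2)\otimes\jj$.

We claim that $\delta$ is admissible. Consider a linear syzygy $\sum v_sq_s=0$ whose
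fine degree involves an auxiliary vertex. By (A2), $A(K)$ is free over $B$ in this
fine degree. So the syzygy lifts to a syzygy $\sum\tilde v_s\tilde q_s=0$ with
$\tilde q_s\in I(K)_2$. Lift $\delta$ to a map with values in $S_2\otimes\jj$. The
elements $\tilde q_s-\delta(q_s)$ lie in $I_B$, so
\[
\sum v_s\delta(q_s)\in I_B\cap\jj S=\jj I_B,
\]
by flatness. This proves the claim.

Apply Proposition~\ref{prop:tan}(2) to the coordinates of $\delta$ in a basis of
$\jj$. After acting by an element of $\GL(V)(B)$ and changing $K$, both trivially
modulo $\jj$, we have $(I_B)_2=I(K)_2$. By (A1) and Nakayama's lemma, $I_B=I(K)$.
Hence $A(K)$ is flat, and (A2) shows that $K\in\Inc(B)$. This point reduces to
$x_0$, so it lies in the open subscheme $\PGL_N\times X$. Thus $K=r_0\cdot x$ with
$x\in X(B)$ lifting $x_0$ and $r_0\in\GL_N(B)$ trivial modulo $\jj$. Since $r_0$
acts through $\GL(V)$, we have found the required lift.
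\end{proof}

Let $G\subset\Hgr$ be the image of $f$, and let $\mm=(V)\subset S$. Let $E\to G$ be
the vector bundle $\Hom(I_2,A_3)$. To a point $(I,\varphi)$ of $E$ we attach the
ideal
\[
I^\varphi=\langle q+\varphi(q): q\in I_2\rangle+I_3+\mm^4 .
\]
This subspace is an ideal because $V\cdot I_2\subset I_3$, and its ideal of lowest
degree forms is $I$. Conversely, an ideal containing $\mm^4$ whose lowest degree
forms define a point of $G$ has this form for a unique $(I,\varphi)$. So $E$ is the
Bia\l ynicki-Birula cell over $G$. Adding translations, we get
\[
\theta\colon\AAA^n\times E\longrightarrow\Hilb_d(\AAA^n_{\ZZ}).
\]
The next proposition is an instance of the TNT criterion of
\cite{Elementary,Pathologies}. In our situation it has a short direct proof.

\begin{proposition}\label{prop:cell}
The morphism $\theta$ is an open immersion.
\end{proposition}

\begin{proof}
The map $\theta$ is injective on geometric points, since the support determines the
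translation. We show that it is \'etale at every point $(0,I)$ with $I\in G(\kk)$.
The tangent space of $E$ at $I$ injects into $\Hom_S(I,A)_{\ge0}$, and the
translations inject into $\Hom_S(I,A)_{-1}$ by Proposition~\ref{prop:tan}(1). So
the tangent map is injective, and it remains to prove smoothness.

Let $B\to B_0$ be a small extension, and let $I_B$ be a deformation of $I$ whose
reduction $I_{B_0}$ comes from $(\AAA^n\times E)(B_0)$. After a translation we may
assume that $I_{B_0}\in E(B_0)$. We work in the power series ring $B[[V]]$. For $q$
in a basis of $I_2$, lift the corresponding generator of $I_{B_0}$ to
\[
F_q+\delta(q)\in I_B,\qquad F_q\in\mm^2,\quad\delta(q)\in S_{\le1}\otimes\jj .
\]
These elements generate $I_B$. Since $S_2I_2=S_4$, Nakayama's lemma gives
\begin{equation}\label{eq:four}
\mm^4=\mm^2\cdot(F_q)
\end{equation}
over $B$, and hence over $B_0$.

A linear syzygy $\sum v_qq=0$ lifts to a linear syzygy of the quadratic parts of
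the $F_q$ over $B_0$, because $G$ parameterizes flat families. By \eqref{eq:four}
it can be corrected to a syzygy of the $F_q$ over $B_0$ with coefficients in $\mm$.
Lift these coefficients to $\tilde v_q\in\mm$ over $B$. Then
$\sum\tilde v_q(F_q+\delta(q))$ lies in $I_B\cap\jj B[[V]]=\jj I_B$. Its part of
degree at most two is $\sum v_q\delta(q)$, which therefore vanishes in
$A\otimes\jj$. So $\delta$ is admissible.

By Proposition~\ref{prop:tan}(1), a translation with coefficients in $\jj$ makes
$\delta$ zero. Now $I_B=(F_q)$, and $\mm^4\subset I_B\subset\mm^2$ by
\eqref{eq:four}. The submodule $I_B/\mm^4$ of $\mm^2/\mm^4$ is a direct summand by
flatness. Its image in $S_2$ is spanned by lifts of a basis of $I_2$, so it is a
direct summand too. Hence so is its intersection with $S_3$. The lowest degree forms
of $I_B$ thus define a point of $\Hgr(B)$. It lies in the open subscheme $G$, so
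$I_B\in E(B)$.

The \'etale locus of $\theta$ is open and stable under translations and dilations.
Every point of $E$ has a limit in $G$ under dilations. So $\theta$ is \'etale
everywhere, and being injective on geometric points, it is an open immersion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal U$ be the image of $\theta$. By Propositions~\ref{prop:graded}
and~\ref{prop:cell}, it is open and is a vector bundle over $X\times\GL(V)/H$.

For stable rationality, consider $H_1=\prod\SL(R_e)\times\prod\SL(U_j)$. Suppose
that an element $(t_j)$ of the central torus $\Gm^{20}$ lies in $H_1$. Then
$t_j^2=1$ for all $j$. Since every $m_e$ is odd and every label occurs on an
auxiliary vertex, $t_it_jt_k=1$ for all distinct $i,j,k$. So the $t_j$ are all
equal, and $t_j^2=t_j^3=1$ gives $t_j=1$. Thus $H_1$ is a normal subgroup of $H$,
and $H/H_1$ is a split torus. By Hilbert's Theorem~90, every $H$-torsor over a field
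is trivial. Over any field, $\GL(V)$ is therefore birational to
$H\times\GL(V)/H$. The split reductive group $H$ is rational, and (1) follows.

A point of $\mathcal U(\kk)$ is a local algebra whose associated graded algebra is
some $A(x)$. It has embedding dimension $n$ and socle degree three. Conversely, let
$Z\subset\AAA^n_\kk$ be a local scheme whose associated graded algebra is isomorphic
to $A(x)$. After a translation, its ideal of lowest degree forms lies in the
$\GL(V)$-orbit of $I(x)$, so $Z\in\mathcal U(\kk)$. This proves (2).

An isomorphism $A(x)\simeq A(x')$ induces a graded one, which is given by an element
of $\GL(V)(\kk)$. By Lemma~\ref{lem:inj} it forces $x=x'$. This proves (3).
\end{proof}

\section{Corollaries of Theorem~\ref{thm:main} and examples}\label{sec:cor}

\begin{corollary}[Answer to Question~\ref{q:local}]
Murphy's Law holds for $\coprod_{n,d}\Hilb_d(\AAA^n_{\ZZ})$. More precisely, let $x$
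be a point of a scheme $X$ of finite type over $\ZZ$. Then some Hilbert scheme of
points has a complete local ring isomorphic to
$\widehat{\OO}_{X,x}[[t_1,\dots,t_m]]$ for some $m$.
\end{corollary}

\begin{proof}
We may assume that $X$ is affine. The projection $\mathcal U\to X$ is smooth, and
$x\mapsto I(x)$ is a section of it. Take the image of $x$ under this section.
\end{proof}

\begin{corollary}[Answer to Question~\ref{q:global}]
Let $X$ and $\mathcal U$ be as in Theorem~\ref{thm:main}. The irreducible components
of $X$ correspond bijectively to the components of $\Hilb_d(\AAA^n_{\ZZ})$ that meet
$\mathcal U$. The latter are elementary, that is, they parameterize irreducible
subschemes. Corresponding components have the same generic multiplicity, and the
extension of their function fields is stably rational.

In particular, every variety over a number field or a finite field is stably
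birational, over the prime field, to an elementary component of a Hilbert scheme of
points on an affine space over that prime field.
\end{corollary}

\begin{proof}
The map $\mathcal U\to X$ is smooth and surjective, with geometrically irreducible
and stably rational fibres. This gives the bijection, the multiplicities and the
statement on function fields. Being supported at one point is a closed condition,
and it holds on $\mathcal U$. For the last assertion, take for $X$ an integral
affine model of the variety of finite type over $\ZZ$, and pass to the fibre over
the prime field.
\end{proof}

Components of Hilbert schemes of $\AAA^n_{\mathbb Q}$ or $\AAA^n_{\mathbb F_p}$ are
themselves varieties over the prime field, so this list of stable birational types
is complete.

\begin{example}
Take $X=\Spec\ZZ/p^\nu$. Then $\mathcal U$ is smooth over $\ZZ/p^\nu$. All its
geometric points have the same associated graded algebra, which is defined over
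$\mathbb F_p$. This algebra lifts to $\ZZ/p^\nu$, and its flat deformations exist
only over local Artin rings killed by $p^\nu$. For $\nu=1$ we get a generically
smooth component in characteristic $p$ on which there is a single graded algebra in
general position. The non-liftable algebras of \cite[Section~5]{Pathologies} were
obtained from retractions, which do not determine the scheme structure.
\end{example}

\begin{example}
Let $X$ be a projective model of an abelian variety $Y$ over $\mathbb Q$. Then
$\mathcal U_{\mathbb Q}$ is smooth and maps onto $Y$, with stably rational fibres
and with a section. Two of its geometric points have isomorphic associated graded
algebras exactly when they lie over the same point of $Y$. So a complete abelian
variety is the moduli space of the graded algebras in an open family, and $Y$ is the
Albanese variety of any smooth projective model of the corresponding component.
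\end{example}

\end{document}
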